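\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{mdframed}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\eps}{\varepsilon}

\title{Faster $(\min,+)$ Products of Every Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $(\min,+)$ product of order $h$ takes arrays $A_1,\dots,A_h$, where $A_\ell$ ignores the $\ell$-th coordinate of $i\in[N]^h$, and returns $\min_{k\in[N]}\sum_\ell A_\ell[i_{-\ell},k]$ for every $i$.
Order $2$ is equivalent to All-Pairs Shortest Paths (APSP), and order $h$ is the basic step of dynamic programming at treewidth $h$.
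For every fixed $h\ge2$ and polynomially bounded integer entries, we compute this product deterministically in $O(N^{h+1-\delta_h})$ time, where $\delta_h>0$.
To our knowledge, a polynomial improvement over $N^{h+1}$ was known only for $h=2$ (Alman and Vassilevska Williams, 2026).

As consequences, we break the $N^{w+1}$ bound of min-sum variable elimination at every treewidth $w\ge2$, beat exhaustive search for minimum-weight and exact-weight $k$-cliques in $h$-uniform hypergraphs for all $k>h$, and detect $k$-term arithmetic progressions among $n$ polynomially bounded integers in truly subquadratic time.
Our main tool is a data structure for thin products of any number of arrays.
It rests on one telescoping identity and calls no fast matrix multiplication algorithm.
\end{abstract}

\section{Introduction}

Minimizing a sum of cost tables by eliminating one variable at a time is among the most widely used forms of dynamic programming \cite{BB72,Dec99}.
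If the variables take $N$ values and interact along a graph of treewidth $w$, each elimination takes $O(N^{w+1})$ time, although the table it produces has only $N^w$ entries.
For $w=2$ this step is the $(\min,+)$ matrix product, which is equivalent to APSP.
Alman and Vassilevska Williams \cite{AV26}, presenting an algorithm found by Anthropic, recently showed that it takes truly subcubic time.
Their algorithm has since been simplified \cite{KL26,SY26}, and its exponent has been lowered for both integer and real weights \cite{SY26,Maj26,BZ26}.
This raises the question of whether the speedup is special to matrices, or whether $N^{w+1}$ is the wrong bound for every $w$.

We show that it is the wrong bound for every $w\ge 2$.
For $i\in[N]^h$, let $i_{-\ell}$ be $i$ with its $\ell$-th coordinate deleted.
The \emph{$(\min,+)$ product of order $h$} with inner dimension $M$ is
\[
(A_1*\dots*A_h)[i]=\min_{k\in[M]}\ \sum_{\ell=1}^h A_\ell[i_{-\ell},k],\qquad i\in[N]^h .
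\]
For example, order $3$ asks for $\min_k (A_1[y,z,k]+A_2[x,z,k]+A_3[x,y,k])$ for all $x,y,z$.
Fixing $z$ does not give a matrix product, because $A_3$ then depends on all three remaining indices.

\begin{theorem}\label{thm:main}
For every $h\ge2$ there is a $\delta_h>0$ such that the $(\min,+)$ product of order $h$, with inner dimension $N$ and polynomially bounded integer entries, can be computed deterministically in $O(N^{h+1-\delta_h})$ time.
\end{theorem}

This follows from a bound that approaches the output size when the inner dimension is small.

\begin{theorem}\label{thm:thinmin}
For every $h\ge2$ and $\eps>0$ there is an $\eta>0$ such that the $(\min,+)$ product of order $h$, with inner dimension $M\le N^\eta$ and polynomially bounded integer entries, can be computed deterministically in $\tO(N^hM^\eps)$ time.
\end{theorem}

We give three applications. The first answers the question above.

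\begin{corollary}[Variable Elimination]\label{cor:tw}
Fix $w\ge2$. Suppose we are given $n$ variables with domain $[N]$, $m$ integer cost tables on at most $w$ variables each, and a width-$w$ tree decomposition of the graph that joins variables sharing a table.
If $n$, $m$ and all costs are polynomially bounded in $N$, then an assignment of minimum total cost can be found deterministically in $O(nN^{w+1-\delta_w}+mN^w)$ time.
\end{corollary}

The condition on the tables is necessary, since one table on $w+1$ variables already has $N^{w+1}$ entries.

\begin{corollary}[Weighted Hypercliques]\label{cor:hc}
Fix $k>h\ge2$. In an $h$-uniform hypergraph on $N$ vertices with polynomially bounded integer hyperedge weights, we can compute the minimum weight of a $k$-clique, and decide whether some $k$-clique has a given weight, deterministically in $O(N^{k-\delta_h\lfloor k/(h+1)\rfloor})$ time.
\end{corollary}

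\begin{corollary}[Arithmetic Progressions]\label{cor:ap}
For every $k\ge3$ there is a randomized algorithm that decides whether a set of $n$ polynomially bounded integers contains a nonconstant $k$-term arithmetic progression in $\tO(n^{2-2\delta_{k-1}/k})$ time.
\end{corollary}

The closest earlier results, besides \cite{AV26}, are the recent hyperclique algorithms of Fischer \cite{Fis26} and of Alman, Li, Pant, Pratt, and Williams \cite{ALPPW26}.
Fischer observes that his algorithm for unweighted hypercliques, combined with a reduction from \cite{ABDN18}, handles weights when $k>2h$.
Variable elimination corresponds to the extreme case $k=h+1$, which this reduction does not reach.
He also obtains subquadratic detection of progressions in subsets of $\{0,\dots,n\}$, using a reduction from \cite{DFG+26}.
Corollary~\ref{cor:ap} is subquadratic in the size of the set, however sparse it is in its polynomial range.

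Our algorithm follows the framework of Saha and Ye \cite{SY26}, which builds on \cite{BGSV19,JPSX26}.
It reduces minimization to equality tests, reduces these modulo a small number, and searches depth-first among the surviving candidates.
For matrices, the candidates are located by the thin matrix product of \cite{AV26}.
Our main technical contribution is a thin product for any number of arrays.

\begin{theorem}[Thin Tensor Product]\label{thm:thin}
For all constants $h\ge1$, $\eps>0$ and $\kappa\ge0$ there is a constant $c$ with the following property.
Let $D\ge2$ and $N_1,\dots,N_h\ge D^c$, let $X_1,\dots,X_h$ be arrays over a commutative ring, and define
\[
Z[i]=\sum_{r\in[D]}\ \prod_{\ell=1}^h X_\ell[i_{-\ell},r],\qquad i\in[N_1]\times\dots\times[N_h].
\]
After deterministic preprocessing in $O(N_1\cdots N_h/D^\kappa)$ time, any entry $Z[i]$ can be computed in $O(D^\eps)$ time.
Ring operations are counted at unit cost.
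\end{theorem}

For $h=2$, a data structure of this kind, with far better constants, appears in \cite{AV26}.
It matters that $\eps$ can be small.
Encoding the weights enlarges the inner dimension from $M$ to at least about $M^2$, so a saving of a tiny power of $D$, which suffices for unweighted hypercliques, would not help us.

The proof of Theorem~\ref{thm:thin} draws on two earlier ideas.
One is to superimpose many inputs so that the unwanted terms are constant along one direction.
This comes from Sch\"onhage's identity \cite{Sch81}, as used in \cite{Cop82,AV26}.
The other is to multiply the arrays in different orders in different terms of a signed sum.
Fischer \cite{Fis26} uses this together with an induction on $h$, and notes that it also underlies the recent refutations of the Exponential Time Hypothesis.
Our new step is Lemma~\ref{lem:split}, which applies to any subset of the arrays.
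Each of its terms either gives that subset a long index that all its members ignore, or removes a digit of the summation index from one member.

\paragraph{Limitations and Open Problems.}
Our savings $\delta_h$ are extremely small, and $1/\delta_h$ grows like a tower of exponentials in $h$.
For $h=2$ we obtain a short, self-contained proof that APSP is truly subcubic, but we do not improve its exponent.
We leave open whether $\delta_h$ can be inverse polynomial in $h$.
We also leave open the case of real entries for $h\ge3$; see \cite{AV26,BZ26,FPS26} for $h=2$.

\section{Preliminaries}

We write $[N]=\{1,\dots,N\}$ and $\Z_m=\Z/m\Z$, and $\mathbf 1[\cdot]$ is the indicator of a condition.
We work on a word RAM with $O(\log N)$-bit words, and assume that $N$ is sufficiently large.
An integer is polynomially bounded if its absolute value is $N^{O(1)}$.
The constants $\delta_h$ and $\eta$ do not depend on the degree of this polynomial.
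The notation $O(\cdot)$ hides factors that depend on the fixed parameters, and $\tO(\cdot)$ also hides powers of $\log N$.
We use two standard facts about primes: the $t$-th prime is $O(t\log t)$, and $[P,2P]$ contains $\Theta(P/\log P)$ primes.

\section{Faster \texorpdfstring{$(\min,+)$}{(min,+)} Tensor Multiplication}

In this section we derive Theorems~\ref{thm:main} and~\ref{thm:thinmin} from Theorem~\ref{thm:thin}, which is proved in Section~\ref{sec:thin}.
We first describe a Las Vegas algorithm, and then remove its one random choice.
We may assume that $\eps\le1$ and $2\le M\le N$.

\paragraph{Step 1: Reduction to Equality Tests.}
We reduce the product to the following problem.

\begin{definition}[Witness Problem]
The input consists of arrays $A_1,\dots,A_h$ as above and an array $C$ indexed by $[N]^h$, all with polynomially bounded integer entries. Let
\[
\Delta(i,k)=\sum_{\ell=1}^h A_\ell[i_{-\ell},k]-C[i].
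\]
For every $i\in[N]^h$, decide whether $i$ has a \emph{witness}, that is, some $k\in[M]$ with $\Delta(i,k)=0$.
\end{definition}

\begin{lemma}[Reduction to the Witness Problem]\label{lem:scale}
A $(\min,+)$ product of order $h$ can be computed by $O(\log N)$ calls to the Witness Problem with the same $h,N,M$, and $\tO(N^h)$ additional time.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:scale}]
We use the usual scaling argument (see \cite{JPSX26,SY26} for $h=2$).
Shift the entries so that they are nonnegative. If all are zero, so is the product.
Otherwise let $A'_\ell=\lfloor A_\ell/2\rfloor$ and compute $C'=A'_1*\dots*A'_h$ recursively.
Since $2A'_\ell\le A_\ell\le 2A'_\ell+1$ entrywise, the desired entry at $i$ lies between $2C'[i]$ and $2C'[i]+h$.
Solve the Witness Problem for $C=2C'+s$ with $s=0,\dots,h$, and for each $i$ return the least value that has a witness.
The recursion has depth $O(\log N)$.
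\end{proof}

\paragraph{Step 2: Counting Candidates.}
Given a modulus $m$, call $(i,k)$ a \emph{candidate} if $m$ divides $\Delta(i,k)$.
A candidate is \emph{false} if $\Delta(i,k)\neq0$, and $F(m)$ denotes the number of false candidates.
Let $H=O(\log N)$ be a positive integer that bounds the number of distinct prime factors of every nonzero $\Delta(i,k)$.
If $m$ is uniformly random among the first $MH$ primes, then $m=\tO(M)$ and
\begin{equation}\label{eq:false}
\mathbb E[F(m)]\le N^hM\cdot\frac{H}{MH}=N^h .
\end{equation}
Halve the interval $[M]$ repeatedly to obtain a binary tree of depth $\lceil\log_2 M\rceil$.
We call its $2M-1$ intervals \emph{blocks}.

\begin{lemma}[Candidate Counting]\label{lem:count}
There is an $\eta>0$, depending only on $h$ and $\eps$, such that the following holds whenever $M\le N^\eta$ and $m=\tO(M^2)$.
After $O(N^h)$ preprocessing time, given any $i$ and any block $K$, we can count the candidates $(i,k)$ with $k\in K$ in $\tO(M^{\eps/2})$ time.
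\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
For each block $K$ and each $\rho\in\Z_m$ we set up one thin product.
Its summation index ranges over the tuples $r=(k,\rho_1,\dots,\rho_h)\in K\times\Z_m^h$ with $\rho_1+\dots+\rho_h=\rho$, and its arrays are
\[
X_\ell[i_{-\ell},r]=\mathbf 1\bigl[A_\ell[i_{-\ell},k]\equiv\rho_\ell \pmod m\bigr].
\]
For fixed $i$ and $k$, only the tuple of actual residues can make the product $\prod_\ell X_\ell$ nonzero.
This tuple occurs in the sum exactly when $\sum_\ell A_\ell[i_{-\ell},k]\equiv\rho \pmod m$.
Hence, for $\rho=C[i]\bmod m$, the entry $Z[i]$ is the desired count.
It is at most $M$, so we may compute it in the ring $\Z_{M+1}$.

Pad each product with zeros to inner dimension $D=Mm^{h-1}=\tO(M^{2h-1})$.
There are fewer than $2Mm\le 2D$ products.
Apply Theorem~\ref{thm:thin} with query exponent $\eps/(4h)$ and $\kappa=1$, and let $c\ge2$ be a constant for which it holds.
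For $\eta=1/(4hc)$ we have $D^c=\tO(N^{1/2})\le N$, as required.
Writing down all arrays takes $O(N^{h-1}D^2)=O(N^h)$ time, and preprocessing them takes $2D\cdot O(N^h/D)=O(N^h)$ time.
A query takes $O(D^{\eps/(4h)})=\tO(M^{\eps/2})$ time.
\end{proof}

\paragraph{Step 3: Searching the Candidates.}
For each $i\in[N]^h$, we run the following procedure on the block $K=[M]$.

\begin{mdframed}
\textbf{Search a Block $K$.}
\begin{enumerate}
\item Count the candidates $(i,k)$ with $k\in K$. If there are none, return.
\item If $K=\{k\}$, evaluate $\Delta(i,k)$. If it is zero, report a witness and end the entire search for $i$. Otherwise return.
\item If $|K|>1$, search the two halves of $K$ in turn.
\end{enumerate}
\end{mdframed}

Every witness is a candidate, so the search finds a witness if one exists.
Every block that passes the first step is an ancestor of a candidate leaf that the search reaches.
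For each $i$, all but at most one of these leaves are false candidates.
Thus there are $O((N^h+F(m))\log M)$ counting queries in total, and the running time is
\begin{equation}\label{eq:time}
\tO\bigl((N^h+F(m))\,M^{\eps/2}\bigr).
\end{equation}
By \eqref{eq:false}, this is $\tO(N^hM^{\eps/2})$ in expectation.

\subsection{Derandomization}

We build the modulus one small prime at a time, as in \cite{CL15,FKP24,Maj26}.

\begin{proof}[Proof of Theorem~\ref{thm:thinmin}]
Let $t=\lceil M^{\eps/2}\rceil$, and let $\mathcal P$ consist of the first $tH$ primes, each of which is $\tO(M^{\eps/2})$.
Start with $m=1$.
For $J=\lceil2/\eps\rceil$ rounds, choose $p\in\mathcal P$ to minimize the total number of candidates for the modulus $mp$, and replace $m$ by $mp$.

Every modulus considered is $\tO(M^{J\eps/2})=\tO(M^2)$.
Lemma~\ref{lem:count} therefore gives its total number of candidates in $\tO(N^hM^{\eps/2})$ time.
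All rounds together take $\tO(N^hM^\eps)$ time.

The number of pairs with $\Delta(i,k)=0$ does not depend on the modulus, so the chosen prime also minimizes $F(mp)$.
A false candidate for $mp$ is a false candidate for $m$ whose value $\Delta(i,k)$ is divisible by $p$.
Hence $\sum_{p\in\mathcal P}F(mp)\le H\cdot F(m)$, and the chosen prime satisfies $F(mp)\le F(m)/t$.
Since $F(1)\le N^hM$ and $t^J\ge M$, the final modulus has $F(m)\le N^h$.
By \eqref{eq:time}, the Witness Problem is solved deterministically in $\tO(N^hM^\eps)$ time.
Lemma~\ref{lem:scale} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\eps=1/2$, and cut the range of $k$ into $O(N^{1-\eta})$ intervals of length at most $N^\eta$.
Apply Theorem~\ref{thm:thinmin} to each interval and take entrywise minima.
The total time is $\tO(N^{h+1-\eta/2})$, so we may set $\delta_h=\eta/3$.
\end{proof}

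The same partition solves the Witness Problem with $M=N$ deterministically in $O(N^{h+1-\delta_h})$ time.
We use this in Section~\ref{sec:app}.

\section{Thin Tensor Products}\label{sec:thin}

Suppose that several arrays all ignore the same long index.
Their product is then much smaller than the output, so we can compute it in advance and continue with fewer arrays.
Initially no two arrays ignore a common index, and our goal is to create one.
To record our progress, we allow an index for every subset of the arrays.

\begin{definition}[Network]
A \emph{network} has, for each nonempty $S\subseteq[h]$, an \emph{outer index} $i_S\in[N_S]$ and an \emph{inner index} $r_S\in[D_S]$.
It also has $h$ arrays, called \emph{factors}.
The factor $X_\ell$ is indexed by the $i_S$ with $\ell\notin S$ and the $r_S$ with $\ell\in S$.
The \emph{output} of the network is indexed by all outer indices, and equals the sum of $X_1\cdots X_h$ over all inner indices.
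Its \emph{shape} is the list of all $N_S$ and $D_S$, and its \emph{volume} is $\prod_S N_S$.
\end{definition}

Thus the factors in $S$ ignore $i_S$, and only they depend on $r_S$.
We abbreviate $i_{\{\ell\}}$ and $N_{\{\ell\}}$ to $i_\ell$ and $N_\ell$.
The input of Theorem~\ref{thm:thin} is the network with outer sizes $N_1,\dots,N_h$, with $D_{[h]}=D$, and with all other sizes equal to $1$.

\begin{lemma}[Splitting]\label{lem:split}
Let $a,L\ge2$ be integers, and let $S\subseteq[h]$ have size $s\ge2$.
Consider a network of volume $V$ in which $a^s$ divides $D_S$, and $La^{L-1}$ divides $N_\ell$ for all $\ell\in S$.
It has \emph{children}, which are networks of the following $s+1$ types.
\begin{itemize}
\item In the children of type $0$, $N_S$ is multiplied by $L$ and $D_S$ is divided by $a^s$. Their total volume is $a^sV$.
\item In the children of type $\ell\in S$, $D_S$ is divided by $a$ and $D_{S\setminus\{\ell\}}$ is multiplied by $a$. For each $\ell$, their total volume is $V$.
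\end{itemize}
In every child, $N_j$ is divided by $a^{L-1}$ for each $j\in S$, and $N_{\min S}$ is further divided by $L$.
All other sizes are unchanged.

Each entry of a factor of a child is a sum of at most $L$ entries of a factor of the parent.
Each output entry of the parent is a signed sum of $a^s$ output entries of children of type $0$, and one output entry of a child of each type $\ell\in S$.
\end{lemma}

The point of the lemma is that the number of terms, $a^s+s$, does not depend on $L$.

\begin{proof}[Proof of Lemma~\ref{lem:split}]
For each $\ell\in S$, split a string $u_\ell\in[a]^{L-1}$ off the index $i_\ell$.
From $i_{\min S}$, also split off a \emph{position} $p\in[L]$.
From the inner index $r_S$, split off $s$ digits $t=(t_\ell)_{\ell\in S}\in[a]^S$.
Let $u=(u_\ell)_{\ell\in S}$.
We display only the indices $p,u,t$ and carry all remaining indices along unchanged.
Thus the factors are $X_\ell[p,u,t]$ for $\ell\in S$, and $X_j[p,u]$ for $j\notin S$.
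Since $u_\ell$ is part of $i_\ell$, the factor $X_\ell$ does not depend on $u_\ell$.

A \emph{cell} is a tuple $v=(v_\ell)_{\ell\in S}$ of strings $v_\ell\in[a]^L$.
For a position $p$, let $t^p(v)=(v_\ell[p])_{\ell\in S}$ consist of the $p$-th digits, and let $u^p(v)$ be what remains when these digits are deleted.
Conversely, let $v(p,u,t)$ be the cell obtained by inserting $t_\ell$ into $u_\ell$ at position $p$, for every $\ell\in S$.
For $\ell\in S$, define
\[
Y_\ell[v]=\sum_{q=1}^{L}X_\ell[q,u^q(v),t^q(v)],
\qquad
E_\ell[p,u,t]=Y_\ell[v(p,u,t)]-X_\ell[p,u,t].
\]

\begin{claim}\label{clm:flat}
$E_\ell[p,u,t]$ does not depend on $t_\ell$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{clm:flat}]
Let $v=v(p,u,t)$. The term $q=p$ of $Y_\ell[v]$ is $X_\ell[p,u,t]$, so $E_\ell[p,u,t]$ is the sum of the terms with $q\ne p$.
Because $X_\ell$ ignores $u_\ell$, the $q$-th term depends on the string $v_\ell$ only through the digit $v_\ell[q]$.
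Changing $t_\ell$ changes only the digit $v_\ell[p]$ of the cell.
\end{proof}

Now replace $Y_\ell$ by $X_\ell$ in the product $\prod_{\ell\in S}Y_\ell$, one factor at a time.
With $Y_\ell$ evaluated at $v(p,u,t)$, and $X_\ell$ and $E_\ell$ at $(p,u,t)$, we get the telescoping identity
\begin{equation}\label{eq:tele}
\prod_{\ell\in S}X_\ell
=\prod_{\ell\in S}Y_\ell
-\sum_{\ell\in S}\Bigl(\prod_{j\in S,\ j<\ell}X_j\Bigr)\,E_\ell\,\Bigl(\prod_{j\in S,\ j>\ell}Y_j\Bigr).
\end{equation}
Multiply \eqref{eq:tele} by $\prod_{j\notin S}X_j[p,u]$, and sum over $t$ and all remaining inner indices.
The left side becomes the output entry $Z[p,u]$.
We define the children so that they compute the terms on the right.
In doing so, note that $Y_\ell$ and $E_\ell$ ignore every undisplayed index that $X_\ell$ ignores.

\emph{Type $0$.}
There is one child for each cell $v$.
Its factors are $Y_\ell[v]$ for $\ell\in S$, and $X_j[p,u^p(v)]$ for $j\notin S$.
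Here $p$ remains an outer index.
No factor in $S$ depends on it, so we make it part of $i_S$.
The digits $t$ no longer occur.
If $Z_v[p]$ denotes the output of this child, then the first term of \eqref{eq:tele} contributes
$\sum_{t\in[a]^S}Z_{v(p,u,t)}[p]$, since $u^p(v(p,u,t))=u$.
There are $a^{sL}$ children of this type, each of volume $V/a^{s(L-1)}$.

\emph{Type $\ell\in S$.}
There is one child for each pair $(p,u)$.
Its factors in $S$ are those of the $\ell$-th summand of \eqref{eq:tele}, and its other factors are $X_j[p,u]$.
The digits $t$ remain inner indices.
By Claim~\ref{clm:flat}, only the factors in $S\setminus\{\ell\}$ depend on $t_\ell$, so we make $t_\ell$ part of $r_{S\setminus\{\ell\}}$.
The other digits of $t$ return to $r_S$.
There are $La^{s(L-1)}$ children of this type, each of volume $V/(La^{s(L-1)})$.

If $Z_{\ell,p,u}$ denotes the output of the latter child, we have shown that
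\[
Z[p,u]=\sum_{t\in[a]^S}Z_{v(p,u,t)}[p]-\sum_{\ell\in S}Z_{\ell,p,u}.
\]
The shapes and the factors of the children are as stated.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:thin}]
We use induction on $h$, for all $\eps$ and $\kappa$ at once.
For $h=1$, every output entry equals $\sum_rX_1[r]$.
We compute this sum in $O(D)$ time, so $c=\kappa+1$ suffices.

Let $h\ge2$, and assume $\eps\le1$.
Let $c_0\ge\kappa+2$ be an integer for which the theorem holds at all orders below $h$, with parameters $\eps/3$ and $\kappa+1$.
Choose integers
\[
a\ge(h+1)^{3h/\eps},\qquad \lambda\ge 3h2^hc_0/\eps,\qquad L=a^\lambda,\qquad c=c_0+2hL .
\]
Pad with zeros so that $D=a^d$ for an integer $d\ge1$, and so that every $N_\ell$ is a power of $a$ and at least the new value of $D^c$.
This increases each size by at most a constant factor.
Let $V=N_1\cdots N_h$.
We build a tree of networks, rooted at the input, as follows.

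\begin{mdframed}
\textbf{Preprocess a Network.} Apply the first rule that fits. In each rule $S$ ranges over sets of size at least $2$, and we take the lexicographically first eligible set.
\begin{enumerate}
\item \emph{Merge.} Suppose $N_S\ge D^{c_0}$ for some $S$. Enumerate the values of all outer indices other than $i_S$ and $(i_j)_{j\notin S}$. For each choice, multiply the factors in $S$ into a single array, and combine all inner indices into one, padded to size $D$. Preprocess the resulting product of order $h-|S|+1$ by induction.
\item \emph{Split.} Suppose $D_S\ge a^{|S|}$ for some $S$. Apply Lemma~\ref{lem:split} to $S$ and preprocess all children.
\item \emph{Stop.} Otherwise, sum each factor $X_\ell$ over its own inner index $r_{\{\ell\}}$ and store the result.
\end{enumerate}
\end{mdframed}

In the first rule, the merged array ignores $i_S$ and each other factor $X_j$ ignores $i_j$, so we do obtain a product of the required form.

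To answer a query at a merged network, we make one query to a structure of lower order.
At a split network, we use the signed sum of Lemma~\ref{lem:split}.
At a stopped network, the remaining inner indices take at most $a^{h2^h}=O(1)$ values, and we evaluate the sum directly.

\paragraph{The Depth of the Tree.}
All sizes remain powers of $a$, and $\prod_SD_S\le D$ throughout.
Consider the nonnegative potential
\[
\Phi=\sum_S|S|\log_aD_S ,
\]
which equals $hd$ at the root.
It drops by $s^2$ in a child of type $0$, and by $1$ in every other child.
Hence the tree has depth at most $hd$.
Each split divides each $N_\ell$ by at most $La^{L-1}\le a^{2L}$, and initially $N_\ell\ge D^{c_0}(a^{2L})^{hd}$.
It follows that the divisibility conditions of Lemma~\ref{lem:split} hold at every split, and that
\begin{equation}\label{eq:long}
N_\ell\ge D^{c_0}\quad\text{for all $\ell\in[h]$, in every network of the tree.}
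\end{equation}
In particular, the induction hypothesis applies whenever we merge.

\paragraph{The Size of the Tree.}
A step of type $0$ multiplies some $N_S$ with $|S|\ge2$ by $a^\lambda$.
These sizes never decrease, and splitting ends once one of them reaches $a^{c_0d}$.
Thus every path from the root has at most
\[
T=2^h(c_0d/\lambda+1)
\]
steps of type $0$.
Group the networks by the sequence of types on the path leading to them.
All networks in one group have the same shape.
By Lemma~\ref{lem:split}, a group has total volume at most $a^{hT}V$, and one query at the root leads to at most $a^{hT}$ queries in the group.
Our choice of $\lambda$ gives $a^{hT}=O(D^{\eps/3})$.
The number of groups is $O((h+1)^{hd})$, which is $O(D^{\eps/3})$ by our choice of $a$.

We conclude that all networks together have volume $O(D^{2\eps/3}V)$, and that one query at the root leads to $O(D^{2\eps/3})$ queries in the tree.

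\paragraph{Putting it Together.}
A query at a split or stopped network takes $O(1)$ time apart from its recursive calls.
A query at a merged network takes $O(D^{\eps/3})$ time by induction.
The total query time is therefore $O(D^\eps)$.

For the preprocessing, consider a network of volume $V'$.
Its factor $X_\ell$ ignores $i_\ell$, so by \eqref{eq:long} it has at most $V'D/N_\ell\le V'/D^{\kappa+1}$ entries.
Each entry is computed from the parent in $O(L)=O(1)$ time.
If we stop, the additional time is linear in the size of the factors.
If we merge, the volumes of the products of lower order add up to $V'$.
Each of their arrays ignores an index of size at least $D^{c_0}$, so writing them all down takes $O(V'/D^{\kappa+1})$ time.
By induction, preprocessing them takes $O(V'/D^{\kappa+1})$ time as well.
Summing over the tree gives $O(D^{2\eps/3}V/D^{\kappa+1})=O(V/D^\kappa)$.
\end{proof}

\section{Applications}\label{sec:app}

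\begin{proof}[Proof of Corollary~\ref{cor:tw}]
To eliminate a variable $x$, we replace the tables containing $x$ by one table, namely the minimum of their sum over $x$.
The new table depends on the \emph{neighbors} of $x$, which are the other variables of those tables.
A tree decomposition of width $w$ gives an elimination order in which every variable has at most $w$ neighbors when it is eliminated \cite{Dec99}.
Hence every table, original or new, has at most $w$ variables, and its entries remain polynomially bounded.

If $x$ has fewer than $w$ neighbors, we add its tables into one array of size at most $N^w$ and minimize directly.
Suppose instead that its neighbors are $y_1,\dots,y_w$.
A table containing $x$ has at most $w-1$ other variables, so it omits some $y_\ell$.
Start with zero arrays $A_1,\dots,A_w$, where $A_\ell$ is indexed by $(y_{-\ell},x)$, and add each table into an array $A_\ell$ for which it omits $y_\ell$.
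The new table is then $A_1*\dots*A_w$, which we compute by Theorem~\ref{thm:main}.

Each of the at most $m+n$ tables is added into an array at most once, in $O(N^w)$ time, and there are at most $n$ products.
An optimal assignment is recovered in reverse order by trying the $N$ values of each variable.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hc}]
We search over $k$-tuples of vertices.
Let $U$ bound the absolute values of the weights, and let $\tau$ be the target weight (take $\tau=0$ when minimizing).
If $h$ positions of a tuple do not form a hyperedge, for instance because a vertex repeats, give them weight $2\binom khU+|\tau|+1$.
A tuple that is not a clique then weighs more than $\tau$ and more than $\binom khU$, which bounds the weight of every clique.

Let $b=\lfloor k/(h+1)\rfloor$, and enumerate the vertices in $k-b(h+1)$ of the positions.
Group the other positions into variables $y_1,\dots,y_{h+1}\in[N^b]$.
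Every set of $h$ positions misses some group.
The weight of the tuple is therefore $\sum_{\ell=1}^{h+1}B_\ell[y_{-\ell}]$, for arrays $B_\ell$ that can be built in $O(N^{bh})$ time.
Regard $y_{h+1}$ as the inner index.
The minimum weight is the least entry of $(B_1*\dots*B_h)+B_{h+1}$.
The exact-weight question is the Witness Problem with $C=\tau-B_{h+1}$.
Either takes $O(N^{b(h+1-\delta_h)})$ time for each of the $N^{k-b(h+1)}$ enumerated choices.
\end{proof}

The last proof uses the classical encoding of progressions as hypercliques \cite{FR02}; see \cite{DFG+26} for the algorithmic reduction in a dense universe.
We apply the encoding modulo a prime, and let the weights check the progression over the integers.

\begin{proof}[Proof of Corollary~\ref{cor:ap}]
After a shift, let the input be $A\subseteq[U]$.
Choose a random prime $q\in[Q,2Q]$, where $Q=n\lceil\log_2 n\rceil^2$.
Discard every element that shares its residue modulo $q$ with another element, and color the remaining elements red or blue at random.
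For $0\le j<k$ and $x\in\Z_q$, let $f_j(x)$ be the remaining element congruent to $x$.
We leave $f_j(x)$ undefined if there is no such element, if $j=0$ and it is blue, or if $j=1$ and it is red.

Let $N=\lceil q^{2/k}\rceil$, and choose independent uniformly random functions $y_0,\dots,y_{k-1}\colon[N]\to\Z_q$.
For $\alpha=(\alpha_0,\dots,\alpha_{k-1})\in[N]^k$, put
\[
x_j(\alpha)=\sum_{\ell=0}^{k-1}(j-\ell)\,y_\ell(\alpha_\ell)\in\Z_q .
\]
These $k$ values form a progression in $\Z_q$, and $x_j(\alpha)$ does not depend on $\alpha_j$.
Define integers $\beta_0,\dots,\beta_{k-1}$ by the identity
\[
\sum_{j=0}^{k-1}\beta_ja_j=\sum_{j=1}^{k-2}(8U)^j(a_{j-1}-2a_j+a_{j+1}).
\]
For $a_0,\dots,a_{k-1}\in[U]$, each second difference has absolute value less than $2U$, so this sum vanishes exactly on progressions.
Let $B_j[\alpha_{-j}]=\beta_jf_j(x_j(\alpha))$ if this is defined, and $B_j[\alpha_{-j}]=1+U\sum_\ell|\beta_\ell|$ otherwise.
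We accept if $\sum_jB_j[\alpha_{-j}]=0$ for some $\alpha$.
This is a Witness Problem of order $k-1$, and takes $O(N^{k-\delta_{k-1}})=\tO(n^{2-2\delta_{k-1}/k})$ time.
If we accept, then $A$ contains a progression, and it is nonconstant because its first two terms have different colors.

Conversely, fix a nonconstant progression $a_0,\dots,a_{k-1}$ in $A$.
A nonzero difference of two elements has $O(1)$ prime factors in $[Q,2Q]$.
Hence some term is discarded with probability $O(n\log Q/Q)=o(1)$.
If none is, the first two terms receive the required colors with probability $1/4$.
It remains to show that the number $R$ of tuples $\alpha$ with $(x_0(\alpha),x_1(\alpha))\equiv(a_0,a_1)\pmod q$ is positive with constant probability.

We have $(x_0(\alpha),x_1(\alpha))=\sum_\ell y_\ell(\alpha_\ell)\cdot(-\ell,1-\ell)$, and any two of the vectors $(-\ell,1-\ell)$ are linearly independent modulo $q$.
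Thus $\mu:=\mathbb E[R]=N^k/q^2\ge1$.
Given that $\alpha$ is counted, a tuple differing from it in exactly one coordinate is counted with probability $1/q$.
A tuple differing in more coordinates is counted with probability $1/q^2$.
Since $k\ge3$, for large $n$ we get
\[
\mathbb E[R^2]\le\mu\,(1+kN/q+\mu)\le3\mu^2,
\qquad\text{and so}\qquad
\Pr[R>0]\ge\frac{\mu^2}{\mathbb E[R^2]}\ge\frac13 .
\]
One trial therefore accepts with probability at least $1/12-o(1)$, and $O(\log n)$ independent trials succeed with high probability.
\end{proof}

\end{document}
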